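\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{notation}[prop]{Notation}
\newtheorem{example}[prop]{Example}
\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}%
            {\nolinebreak $\Box$ \end{trivlist}}

\def\bbC{{\mathbb C}} \def\bbQ{{\mathbb Q}} \def\bbZ{{\mathbb Z}}
\def\bbP{{\mathbb P}} \def\bbH{{\mathbb H}}
\newcommand{\clC}{{\mathcal C}} \newcommand{\clE}{{\mathcal E}}
\newcommand{\clG}{{\mathcal G}} \newcommand{\clO}{{\mathcal O}}
\newcommand{\clQ}{{\mathcal Q}} \newcommand{\clT}{{\mathcal T}}
\newcommand{\clU}{{\mathcal U}} \newcommand{\clV}{{\mathcal V}}
\newcommand{\hG}{{\widehat G}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\im}{\operatorname{Im}}

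\begin{document}
\title[Genus one GW theory of free quotients]{Genus one Gromov-Witten theory\\
of free quotients of Calabi-Yau\\ complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth Calabi-Yau complete intersection of dimension at least three in a projective space, and let $G$ be a finite group acting freely on $Y$. We compute the genus one Gromov-Witten invariants of $Y/G$ in every integral homology class. For the quotient of the quintic threefold by $(\bbZ/5)^2$ this proves the prediction made by Aspinwall and Morrison in 1994.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the count of elliptic curves on Calabi-Yau manifolds which are not simply connected. Let $Y$ be a smooth Calabi-Yau complete intersection of dimension $m\geq 3$ in a projective space, let $G$ be a finite group acting freely on $Y$, and put $X=Y/G$. Rational curves on $X$ lift to $Y$, so nothing new happens in genus $0$. Elliptic curves need not lift, and their classes need not even come from $Y$: the cokernel of $H_2(Y,\bbZ)\to H_2(X,\bbZ)$ is the Schur multiplier $H_2(G,\bbZ)$.

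Aspinwall and Morrison \cite{AM} examined this phenomenon for the quotient of the quintic threefold by $(\bbZ/5)^2$. From the holomorphic anomaly equation \cite{BCOV} and a direct count of the curves of lowest degree they predicted the whole genus one potential, and with it the numbers $10,10,70,280,888,\dots$ of elliptic curves. Gopakumar and Vafa \cite{GV} gave a physical explanation of the exponents in such formulas by counting irreducible representations. Formulas of this type are in current use in physics, see e.g.\ \cite{Mc}. The dependence of curve counts on torsion in $H_2(X,\bbZ)$, a matter also raised in \cite{AM}, was studied in genus $0$ in \cite{BKOS}.

For trivial $G$ the genus one invariants were computed by Zinger \cite{Zi} and Popa \cite{Po}. Kim and Lho \cite{KL} gave a second proof, using quasimaps and the wall-crossing formula of Ciocan-Fontanine and Kim \cite{CK}. All these proofs localize with respect to a torus acting on the projective space. In the example of Aspinwall and Morrison no nontrivial torus commutes with $G$, and as far as we know their prediction has remained unproved.

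Here we determine the genus one invariants of $X$ for every $m$, every $G$ and every class $\beta\in H_2(X,\bbZ)$. The answer involves $G$ only through its order and the number of commuting pairs of its elements which represent the image of $\beta$ in $H_2(G,\bbZ)$.

The proof has two parts. In the first we compare quasimap invariants of $X$ and $Y$. These are Euler numbers of vector bundles on smooth stacks. Over the locus of smooth curves the stacks and bundles are described by theta functions, and the Euler form of the $L^2$ metric can be integrated exactly (Proposition \ref{thick}). There remain the contributions of the cusps. A cusp at which the vanishing cycle has nontrivial monodromy in $G$ contributes nothing, because $G$ acts freely (Proposition \ref{twisted}). The other cusps together contribute as much as they do for $Y$ (Proposition \ref{untwisted}). In the second part we pass to stable maps by Zhou's wall-crossing theorem \cite{Zh}. That theorem sees only the degree of a curve. To separate integral classes we apply it to banded gerbes over $X$, whose invariants are known from the work of Andreini, Jiang and Tseng \cite{AJT}.

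The resulting formula is Theorem \ref{main}. Character theory converts it into a product formula whose exponents are numbers of irreducible projective representations of $G$, see Theorem \ref{product}. The prediction of \cite{AM} is Corollary \ref{AMcor}.

\subsection*{Conventions}
The ground field is $\bbC$. We write $\ee(x)=\exp(2\pi i x)$, $\bbH$ for the upper half plane, and $\bbP(V)$ for the space of lines in $V$. Twisted curves are balanced, as in \cite{AV}. Smooth Deligne-Mumford stacks are also regarded as complex orbifolds, and integrals over them take generic stabilizers into account. Orbifold Gromov-Witten invariants have insertions from the rigidified inertia stack, as in \cite{AGV} and \cite{CCK}; see \cite[Section 1.6]{Zh} for the comparison with the conventions used there.

\section{Gromov-Witten theory and quasimaps}
This section fixes the notation and states the two general theorems that we will apply.

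\subsection{The target}
Let $V$ be a vector space of dimension $n$. Let $Y\subset\bbP(V)$ be a smooth complete intersection of dimension $m\geq3$ with trivial canonical bundle, not contained in a hyperplane. Let $G$ be a finite group acting freely on $Y$, and $X=Y/G$. The Picard group of $Y$ is generated by $\clO(1)$, so $G\subset PGL(V)$. Let $\hG\subset GL(V)$ be the preimage of $G$. A $\hG$-module has {\em weight} $l$ if each scalar $z\in\bbC^*\subset \hG$ acts on it by $z^l$.

Since $\hG$ is reductive, the ideal of $Y$ has a $\hG$-stable space of minimal generators. Hence the affine cone $W$ over $Y$ is the zero scheme of an equivariant map
$$s=(s_l):V\to U=\bigoplus_l U_l,$$
where $U_l$ has weight $l$, $s_l$ is homogeneous of degree $l$, and $\dim U=n-m-1$. The Calabi-Yau condition gives
\begin{equation}\label{CY}
\sum_l l\dim U_l=n,\qquad \sum_l(l-1)\dim U_l=m+1 .
\end{equation}
We put $\kappa=\prod_l l^{\,l\dim U_l}$. The group $\hG$ acts freely on $W\setminus0$, and $X=(W\setminus 0)/\hG$ is the GIT quotient for the character $\det$.

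\subsection{Curve classes and potentials}
By the Lefschetz theorem the classifying map $X\to B\hG$ is an isomorphism on $\pi_1$ and $\pi_2$. As $\pi_3(B\hG)=0$, it identifies $\Lambda:=H_2(X,\bbZ)$ with $H_2(B\hG,\bbZ)$. In particular every $\hG$-bundle $P$ on a smooth projective curve has a class in $\Lambda$. We write $\clV$, $\clU_l$, $\clU$ for the vector bundles associated with $P$ and $V$, $U_l$, $U$.

Let $H\in H^2(X,\bbQ)$ be the class whose pull-back to $Y$ is the hyperplane class, and let $\deg\beta=\int_\beta H\in\bbQ$. The degree of a $\hG$-bundle is then $\frac1n\deg\clV$. Hopf's exact sequence reads
\begin{equation}\label{Hopf}
0\to\bbZ\ell\to\Lambda\to H_2(G,\bbZ)\to0,
\end{equation}
where $\ell$ comes from the generator of $H_2(Y,\bbZ)$ and $\deg \ell=1$. We denote by $\bar\beta$ the image of $\beta$ in $H_2(G,\bbZ)$. A class $\beta$ is determined by $\deg\beta$ and $\bar\beta$.

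\begin{notation}
Commuting elements $a,b\in G$ define a map $S^1\times S^1\to BG$. Let $a\wedge b\in H_2(G,\bbZ)$ be its class. For $\gamma\in H_2(G,\bbZ)$ put
$$S(\gamma)=\{(a,b)\in G^2\mid ab=ba,\ a\wedge b=\gamma\},\qquad w(\gamma)=\frac{|S(\gamma)|}{|G|}.$$
\end{notation}

We use Novikov variables $q^\beta$, $\beta\in\Lambda$, and abbreviate $q^\ell$ to $q$. The $I$-function of $Y$ is
\begin{equation}\label{Ifun}
\sum_{k\geq0}q^k\,\frac{\prod_l\prod_{i=1}^{lk}(lH+iz)^{\dim U_l}}{\prod_{i=1}^k(H+iz)^n}
=I_0(q)+I_1(q)\frac Hz+O(z^{-2}),
\end{equation}
and the mirror map is $Q^\beta=q^\beta\exp(\deg\beta\cdot I_1/I_0)$. The stack $\overline M_{1,0}(X,\beta)$ has virtual dimension $0$. Let $N_\beta(X)$ be the degree of its virtual class, and set
$$F_X=\sum_{\deg\beta>0}N_\beta(X)Q^\beta,\qquad
\Delta_X=\frac{\chi(X)}{24}\log I_0+\frac1{24}\,\frac{I_1}{I_0}\int_XH\,c_{m-1}(X).$$
The same definitions for the trivial group give series $F_Y$ and $\Delta_Y$ in $q$. Note that $\Delta_Y=|G|\Delta_X$.

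\subsection{Banded gerbes}\label{gerbes}
Let $\alpha:\Lambda\to\mu_r$ be a character. By the universal coefficient theorem it comes from a class in $H^2(B\hG,\mu_r)$, that is, from a central extension of reductive groups
$$1\to\mu_r\to\Gamma\to\hG\to1 .$$
The stack $\clG=[(W\setminus0)/\Gamma]$ is a $\mu_r$-banded gerbe over $X$ whose class takes the value $\alpha(\beta)$ on $\beta$. The components of its rigidified inertia stack are indexed by $\mu_r$, and each has the rational cohomology of $X$. For $\delta\in H^*(X,\bbQ)$ and $\varepsilon\in\mu_r$ let $\delta_\varepsilon$ be the pull-back of $\delta$ to the component with index $\varepsilon$.

\begin{thm}[{\cite[Theorem 7.1]{AJT}}]\label{AJT}
If $\varepsilon_1\cdots\varepsilon_k=\alpha(\beta)$, then
$$\langle(\delta_1)_{\varepsilon_1}\psi^{j_1},\dots,(\delta_k)_{\varepsilon_k}\psi^{j_k}\rangle^\clG_{g,k,\beta}
=r^{2g-1}\langle\delta_1\psi^{j_1},\dots,\delta_k\psi^{j_k}\rangle^X_{g,k,\beta}.$$
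Otherwise the left side is zero.
\end{thm}

\subsection{Quasimaps}
Keep $\Gamma$ as above; the case $r=1$ is allowed. An unmarked {\em stable quasimap} of genus one to $[(V\setminus0)/\Gamma]$ consists of a twisted curve $\clC$, a $\Gamma$-bundle $P$ on $\clC$ and a section $u$ of $\clV$, such that
\begin{enumerate}
\item the coarse curve is a smooth curve of genus one or a cycle of rational curves, and $\clV$ has positive degree on each component;
\item $u$ is not identically zero and vanishes at no node;
\item the induced map $\clC\to[V/\Gamma]$ is representable.
\end{enumerate}
This is what $0^+$-stability means in genus one without markings. Stable quasimaps of degree $d\in\bbQ_{>0}$ form a proper Deligne-Mumford stack $\clQ^\Gamma_d$. The equation $s(u)=0$ defines the closed substack $Q^{0+}_{1,0}(\clG,d)$ of stable quasimaps to $\clG$, which carries a virtual class \cite[Theorem 2.7]{CCK}.

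The following is the case $g=1$, $\mathbf t=0$ of Zhou's wall-crossing formula.\footnote{It does not matter that $\Gamma$ is disconnected. If $V'$ is a faithful $\Gamma$-module, inducing $W$ from $\Gamma$ to $GL(V\oplus V'\oplus V'^*)$ presents the same polarized stack by a connected group.}

\begin{thm}[{\cite[Corollary 1.11.3]{Zh}}]\label{Zhou}
Let $I_\clG(q,z)$ be the quasimap $I$-function of $\clG$, and let $\mu(z)$ be the part of $zI_\clG-z$ with nonnegative powers of $z$. Then
$$\sum_{d>0}q^d\deg[Q^{0+}_{1,0}(\clG,d)]^{vir}
=\sum_{(k,\beta)\neq(0,0)}\frac{q^{\deg\beta}}{k!}\langle\mu(-\psi),\dots,\mu(-\psi)\rangle^\clG_{1,k,\beta}.$$
\end{thm}

\section{Bundles on elliptic curves}
We collect here the classical theory of theta functions, in the form needed for $\hG$-bundles. Let $K=\{A\in\hG\mid |\det A|=1\}$. It is compact, being an extension of $G$ by $U(1)$. We fix $K$-invariant Hermitian metrics on $V$ and on each $U_l$. For $\tau\in\bbH$ put $E_\tau=\bbC/(\bbZ+\tau\bbZ)$ and $y=\im\tau$.

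\subsection{Normal forms}
Let $d\in\bbQ$, and let $A,B\in K$ satisfy
\begin{equation}\label{comm}
BA=\ee(d)AB .
\end{equation}
Then the maps
$$(x,h)\mapsto(x+1,Ah),\qquad (x,h)\mapsto\big(x+\tau,\ \ee(-d(x+\tfrac\tau2))Bh\big)$$
of $\bbC\times\hG$ commute. The quotient is a $\hG$-bundle $P_{\tau,A,B}$ of degree $d$ on $E_\tau$.

\begin{lem}\label{normal}
Let $P$ be a $\hG$-bundle of degree $d$ on $E_\tau$, and let $p$ be a point of the $G$-torsor $P/\bbC^*$ over the origin.
\begin{enumerate}
\item There is a unique pair $(A,B)\in K^2$ satisfying \eqref{comm} for which some isomorphism $P\simeq P_{\tau,A,B}$ takes $p$ to the class of $(0,1)$. The isomorphism is unique up to a scalar.
\item Move $p$ over the segment from $0$ to $t_1+t_2\tau$, with $t_1,t_2$ real, and take the end point as the new origin. Then $(A,B)$ is replaced by $(\ee(dt_2)A,\ee(-dt_1)B)$.
\end{enumerate}
\end{lem}
\begin{pf}
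The point $p$ trivializes the pull-back of $P/\bbC^*$ to $\bbC$. This trivialization lifts to one of the pull-back of $P$, and two lifts differ by an invertible entire function. For any lift, each factor of automorphy is a scalar function times a constant element of $\hG$.

The line bundle $\det\clV$ has degree $nd$. By the Appell-Humbert theorem \cite[\S2]{Mu} its pull-back has a trivialization, unique up to a constant, in which the factors of automorphy for $1$ and $\tau$ are $c$ and $c'\ee(-nd(x+\frac\tau2))$ with constants $c,c'\in U(1)$. Invertible entire functions have $n$-th roots, so this trivialization is induced by one of the lifts above, again unique up to a constant. An entire function with constant $n$-th power is constant. Hence the factors of automorphy of this lift are $A$ and $\ee(-d(x+\frac\tau2))B$ with $A,B\in K$, and \eqref{comm} is the cocycle condition. Conversely every isomorphism as in (1) induces an Appell-Humbert trivialization. This proves (1).

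For (2), note that if a function $f$ transforms by the factors attached to $(A,B)$, then $\ee(dt_2x)f(x+t_1+t_2\tau)$ transforms by those attached to $(\ee(dt_2)A,\ee(-dt_1)B)$.
\end{pf}

\begin{lem}\label{class}
Let $\beta\in\Lambda$ have degree $d$, and let $A,B\in K$ lift a pair $(a,b)\in S(\bar\beta)$. Then \eqref{comm} holds, and $P_{\tau,A,B}$ has class $\beta$.
\end{lem}
\begin{pf}
The commutator of $A$ and $B$ is a scalar of determinant $1$, so \eqref{comm} holds with some rational number $d'$ in place of $d$. The resulting bundle has a class $\beta'$ of degree $d'$ with $\bar\beta'=a\wedge b=\bar\beta$. By \eqref{Hopf}, $d-d'$ is an integer. We may therefore take $d'=d$, and then $\beta'=\beta$.
\end{pf}

\subsection{Theta functions}
Assume $d>0$, and let $Z$ be $V$ or $U_l$. Let $l$ be the weight of $Z$. Sections of the bundle associated with $P_{\tau,A,B}$ and $Z$ are the holomorphic maps $f:\bbC\to Z$ with
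$$f(x+1)=Af(x),\qquad f(x+\tau)=\ee(-ld(x+\tfrac\tau2))Bf(x).$$
Their $L^2$ norm is given by
$$\|f\|^2=\int_{E_\tau}|f(x)|^2\exp\big(-2\pi ld(\im x)^2/y\big),$$
where we integrate against the invariant probability measure. Define
$$\Theta(Z)=\{v=(v_k)_{k\in\bbQ}\mid v_k\in Z,\ Av_k=\ee(k)v_k,\ v_k=Bv_{k+ld}\},$$
assuming from now on that $A$ has finite order, so that its eigenvalues are roots of unity. Put $|v|^2=\sum_{0\leq k<ld}|v_k|^2$. The Hermitian space $\Theta(Z)$ does not depend on $\tau$.

\begin{lem}\label{theta}
The formula
$$f_v(x)=\sum_k v_k\,\ee\Big(\frac{k^2\tau}{2ld}+kx\Big)$$
identifies $\Theta(Z)$ with the space of sections, and $\|f_v\|^2=(2ldy)^{-1/2}|v|^2$.
\end{lem}
\begin{pf}
The first functional equation says that $f$ has such an expansion with $Av_k=\ee(k)v_k$. Comparing coefficients, the second says $v_k=Bv_{k+ld}$. Then $|v_k|$ is periodic in $k$, so the series converges. Integration over the real part of $x$ gives
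$$\|f_v\|^2=\frac1y\sum_k|v_k|^2\int_0^y\exp\Big(-\frac{2\pi ld}{y}\Big(t+\frac{ky}{ld}\Big)^2\Big)dt .$$
The terms with $k$ in one class modulo $ld$ combine to a Gaussian integral over the real line, whose value is $(y/2ld)^{1/2}$.
\end{pf}

\section{The ambient moduli stack}

\subsection{Smoothness}
For projective space the smoothness statement below is due to Marian, Oprea and Pandharipande \cite{MOP}. Let $\pi$ denote the universal curve.

\begin{lem}\label{smooth}
The stack $\clQ^\Gamma_d$ is smooth of dimension $D=nd$, and the singular curves form a divisor in it. The sheaf $\clE_l=\pi_*\clU_l$ is a vector bundle of rank $ld\dim U_l$, so that $\clE=\bigoplus_l\clE_l$ has rank $D$. Moreover
$$\deg[Q^{0+}_{1,0}(\clG,d)]^{vir}=\int_{\clQ^\Gamma_d}c_D(\clE).$$
\end{lem}
\begin{pf}
Let $(\clC,P,u)$ be a point. On the \'etale $G$-cover of $\clC$ defined by $P$, the bundles $\clV$ and $\clU_l$ become $L\otimes V$ and $L^l\otimes U_l$, where $L$ is a line bundle of positive degree on every component. Hence their duals have no sections. The dualizing sheaf of $\clC$ is trivial, so $H^1(\clC,\clV)=H^1(\clC,\clU_l)=0$.

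Thus $\clQ_d^\Gamma$ is open in the vector bundle $\pi_*\clV$ over an open part of the stack of genus one twisted curves with a $\Gamma$-bundle. The latter stack has dimension $0$ and is smooth over the smooth stack of twisted curves. The first assertions follow from this, Riemann-Roch and \eqref{CY}.

Since $W$ is the complete intersection $s=0$, the obstruction theory of $Q^{0+}_{1,0}(\clG,d)$ relative to the stack of curves and bundles is dual to $R\pi_*[\clV\to\clU]=[\pi_*\clV\to\clE]$. This is the obstruction theory of the zero locus of the section $s(u)$ of $\clE$.
\end{pf}

Until Section \ref{wall} we take $\Gamma=\hG$, and we write $\sigma=s(u)$. By Lemma \ref{smooth}, in each connected component of $\clQ^\hG_d$ the locus of smooth curves is connected and dense. The class of $P$ is constant on it.

\begin{notation}
For $\beta\in\Lambda$ of degree $d>0$ let $\clQ_\beta\subset \clQ_d^\hG$ be the union of the components of class $\beta$, let $\clQ_\beta^\circ$ be its locus of smooth curves, and put
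$$M_\beta(X)=\int_{\clQ_\beta}c_D(\clE).$$
If $\beta=d\ell$, let $M_\beta(Y)$ be the same number formed with the trivial group in place of $G$. If $\beta\notin\bbZ\ell$, put $M_\beta(Y)=0$.
\end{notation}

\subsection{The locus of smooth curves}
Let $\clQ_\beta^\sharp\to\clQ_\beta^\circ$ be the $SL_2(\bbZ)$-cover given by the choice of an oriented basis of the first homology group of the curve. For each $(a,b)\in S(\bar\beta)$ fix lifts $A,B\in K$ of finite order. Over $\bbH\times\bbP\Theta(V)$ consider the curves $E_\tau$ with the bundles $P_{\tau,A,B}$, twisted by $\clO(1)$ through $\bbC^*\subset\hG$. Then $\clV$ has the tautological section $f_v$. By Lemma \ref{class} we obtain a holomorphic map
$$\Phi:\coprod_{(a,b)\in S(\bar\beta)}\bbH\times\bbP\Theta(V)\longrightarrow\clQ^\sharp_\beta,
\qquad \Phi^*\clE_l=\Theta(U_l)\otimes\clO(l).$$

\begin{prop}\label{cover}
The map $\Phi$ is \'etale, and each of its fibers has $|G|d^2$ points.
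\end{prop}
\begin{pf}
Fix a point $(C,P,u)$ of $\clQ_\beta^\sharp$; it determines $\tau$. A point $p$ of $\widetilde C=P/\bbC^*$ gives an origin of $C$, hence an isomorphism $C\simeq E_\tau$, hence by Lemma \ref{normal} a pair $(A(p),B(p))$. This defines a map from $\widetilde C$ to the preimage of $S(\bar\beta)$ in $K^2$, which is a disjoint union of tori, one for each $(a,b)$.

A point of the fiber of $\Phi$ consists of $(a,b)$, a line $[v]\in\bbP\Theta(V)$, and an isomorphism of the corresponding quasimap with $(C,P,u)$ respecting the bases. By Lemma \ref{normal}(1), such data correspond bijectively to the points $p$ for which $(A(p),B(p))$ is one of the fixed pairs of lifts.

Give $C$ and each of the tori area $1$, so that $\widetilde C$ has area $|G|$. By Lemma \ref{normal}(2), the map $p\mapsto(A(p),B(p))$ is a covering of a union of these tori, and it multiplies area by $d^2$. Each torus contains exactly one fixed pair. So the fiber has $|G|d^2$ points.

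The source and target of $\Phi$ are smooth of dimension $D$. If $\Phi$ had local degree greater than $1$ at a point of some fiber, then a general nearby fiber would be larger. Hence $\Phi$ is \'etale.
\end{pf}

On a smooth curve, $P$ has a reduction to $K$ for which $\det\clV$ has translation invariant curvature. It is unique up to a scalar $c>0$, which multiplies norms in weight $l$ by $c^l$. Therefore $\|f\|^2/\|u\|^{2l}$ is a well defined Hermitian metric on $\clE_l$ over $\clQ^\circ_\beta$. We call the orthogonal sum of these the {\em $L^2$ metric} of $\clE$, and denote its Chern connection by $\nabla$. By Lemma \ref{theta}, the metric on $\Phi^*\clE_l$ is a constant multiple of
\begin{equation}\label{metric}
y^{(l-1)/2}\,\frac{|v'|^2}{|v|^{2l}},\qquad v\in\Theta(V),\ v'\in\Theta(U_l).
\end{equation}

We also write $y$ for the function on $\clQ^\circ_\beta$ given by the maximum of $\im\tau$ over all oriented bases. It extends continuously to $\clQ_\beta$, with the value $\infty$ at singular curves.

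\begin{prop}\label{thick}
We have
$$\lim_{R\to\infty}\int_{\{y\leq R\}}c_D(\nabla)=\frac{m+1}{48}\,w(\bar\beta)\,\frac{\kappa^d}d .$$
\end{prop}
\begin{pf}
Let $\omega$ be the Fubini-Study form of $\bbP\Theta(V)\simeq\bbP^{D-1}$. For $\tau=t+iy$ let
$$\lambda=-\frac{i}{2\pi}\partial\bar\partial\log y=\frac{dt\wedge dy}{4\pi y^2}.$$
We have $\omega^D=0$ and $\lambda^2=0$. So \eqref{metric} and \eqref{CY} give
$$\Phi^*c_D(\nabla)=\prod_l\Big(l\omega+\frac{l-1}2\lambda\Big)^{ld\dim U_l}
=\kappa^d\,\frac{d(m+1)}2\;\omega^{D-1}\wedge\lambda .$$
The integral of $\lambda$ over the standard fundamental domain of $SL_2(\bbZ)$ is $\frac1{12}$. We must divide by $2$, because $-1$ acts trivially on $\bbH$, and by the degree of $\Phi$. The limit is therefore
$$\frac{|S(\bar\beta)|}{2|G|d^2}\cdot\kappa^d\,\frac{d(m+1)}2\cdot\frac1{12}.$$
\end{pf}

\section{The cusps}
On a smooth curve with $y>1$, the first vector of a basis with $\im\tau=y$ is unique up to sign. We call it the {\em short cycle}. Near a singular curve it is the vanishing cycle of each node, and the monodromy of $P/\bbC^*$ along it generates the stabilizer of that node. Hence for $R>1$ the compact set $\{y\geq R\}\subset\clQ_\beta$ is a disjoint union of two open and closed parts,
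$$\{y\geq R\}=\clQ^{tw}_\beta(R)\sqcup\clQ^{un}_\beta(R).$$
On the first the short monodromy is nontrivial and all nodes are twisted. On the second it is trivial and no node is twisted.

For either part $Z$, let $\eu(Z)$ be the integral of the top Chern form of any connection on $\clE|_Z$ which equals $\nabla$ near $y=R$ (see Appendix \ref{app}). Then
\begin{equation}\label{split}
M_\beta(X)=\int_{\{y\leq R\}}c_D(\nabla)+\eu(\clQ^{tw}_\beta(R))+\eu(\clQ^{un}_\beta(R)).
\end{equation}

\subsection{Twisted cusps}
\begin{prop}\label{twisted}
$\displaystyle\lim_{R\to\infty}\eu(\clQ^{tw}_\beta(R))=0$.
\end{prop}
\begin{pf}
The section $\sigma$ does not vanish at a singular curve in $\clQ_\beta^{tw}(R)$. Otherwise the value of $u$ at a node would be a point of $W\setminus 0$ with nontrivial stabilizer. By compactness, $\sigma$ has no zeros on $\clQ^{tw}_\beta(R)$ for large $R$. Formula \eqref{transgression} of the Appendix and Proposition \ref{cover} then give
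\begin{equation}\label{bdry}
\eu(\clQ^{tw}_\beta(R))=\pm\frac1{2|G|d^2}\sum_{\substack{(a,b)\in S(\bar\beta)\\ a\neq1}}\ \int_{[0,1]\times\bbP\Theta(V)}\eta(h_R,\nabla,\sigma).
\end{equation}
Here $\tau=t+iR$ with $t\in[0,1]$. For the auxiliary metric $h_R$ near the boundary we take the $L^2$ metric multiplied by $R^{-(l-1)/2}$ on $\clE_l$.

We determine the limits of the three arguments of $\eta$ on $[0,1]\times\bbP\Theta(V)$. By \eqref{metric}, $h_R$ depends neither on $t$ nor on $R$. Again by \eqref{metric}, the connection on $\clE_l$ is the Fubini-Study connection plus $(l-1)\,dt/4iR$, and the second term tends to $0$. Finally, regard $s_l$ as a symmetric multilinear map. Multiplying out the series of Lemma \ref{theta}, we find that the $k$-th coefficient of $s_l(f_v)$ in $\Theta(U_l)$ is
$$\sum_{k_1+\dots+k_l=k}s_l(v_{k_1},\dots,v_{k_l})\ \ee\Big(\frac\tau{2d}\sum_{j=1}^l\Big(k_j-\frac kl\Big)^2\Big).$$
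The $k_j$ run through finitely many cosets of $\bbZ$, and $|v_{k_j}|\leq|v|$. As $R\to\infty$ this sum therefore converges, with all derivatives in $t$ and $v$, to its term with $k_1=\dots=k_l$. So $\sigma$ converges to the section
$$\sigma_\infty(v)=\big(s_l(v_{k/l})\big)_{l,k}.$$

Suppose that $\sigma_\infty(v)=0$. Then $s(v_k)=0$ for all $k$. A nonzero $v_k$ is an eigenvector of $A$, so it would give a point of $Y$ fixed by $a\neq1$. Since $G$ acts freely, $v=0$. Thus $\sigma_\infty$ has no zeros on $\bbP\Theta(V)$.

It follows that the integrands in \eqref{bdry} converge uniformly. The limits of the metric, connection and section are pulled back from $\bbP\Theta(V)$, hence so is the limit of $\eta$. But $\eta$ has degree $2D-1$, while $\bbP\Theta(V)$ has real dimension $2D-2$. So the limit is zero.
\end{pf}

\subsection{Untwisted cusps}
Since $1\wedge b=0$, the part $\clQ^{un}_\beta(R)$ is empty unless $\beta=d\ell$ with $d$ an integer.

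\begin{prop}\label{untwisted}
Let $\beta=d\ell$ and $R>1$. The number $\eu(\clQ_\beta^{un}(R))$ does not change when $G$ is replaced by the trivial group.
\end{prop}
\begin{pf}
Let $\clT$ be the double cover of the untwisted part of $\{y>1\}\subset\clQ_\beta$ given by orienting the short cycle. Let $\clT^Y$ be the same stack for the trivial group. For these stacks and their covers, $\eu$ refers to the part $y\geq R$. We must show that $\eu(\clT)=\eu(\clT^Y)$.

{\em Step 1: reduction to cyclic covers.} The orientation of the short cycle determines a {\em long cycle}, which completes it to an oriented basis and is unique modulo the short cycle. On a singular curve it is an oriented loop going once around the cycle of components. For $b\in G$ of order $o(b)$, let $\clT_b\to\clT$ be the finite \'etale map parametrizing the connected components $\widetilde C$ of $P/\bbC^*$ on which the long monodromy is $b$. Every component occurs for exactly one $b$, and then $P/\bbC^*$ has $|G|/o(b)$ components. Hence
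\begin{equation}\label{count}
\eu(\clT)=\sum_{b\in G}\frac{o(b)}{|G|}\eu(\clT_b).
\end{equation}

Fix $b$, put $o=o(b)$, and choose a lift $B\in K$ with $B^o=1$. The component $\widetilde C$ reduces $P$ to $\bbC^*\times\langle B\rangle$. So $P$ is given by a line bundle $L$ of degree $d$ and the $\langle b\rangle$-torsor $\widetilde C$. For $\varepsilon\in\mu_o$ let $J_\varepsilon$ be the flat unitary line bundle associated with $\widetilde C$ and the character $B\mapsto\varepsilon$. Orthonormal bases of eigenvectors of $B$ give orthogonal decompositions
\begin{equation}\label{decomp}
\clV=\bigoplus_iL\otimes J_{\varepsilon_i},\qquad\clU_l=\bigoplus_jL^l\otimes J_{\varepsilon_{l,j}}.
\end{equation}
Let $\clT'_b$ parametrize the same data $(C,L,\widetilde C)$ as $\clT_b$, but with a section $u'$ of $L\otimes V$ in place of $u$, subject to the same nonvanishing condition. On an oriented curve the torsor $\widetilde C$ is unique up to isomorphism and has $o$ automorphisms. So $\clT'_b\to\clT^Y$ is a gerbe of degree $1/o$, and $\eu(\clT'_b)=\eu(\clT^Y)/o$. By \eqref{count} it suffices to prove that $\eu(\clT_b)=\eu(\clT'_b)$.

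{\em Step 2: translations.} Consider a family $(C,L,\widetilde C)$ over a chart of $\clT_b$ or $\clT'_b$. The relative dualizing sheaf has a unique generator with integral $2\pi i$ over the short cycle; on a singular fiber this means a small loop around a node. Its dual is a vertical holomorphic vector field vanishing at the nodes. The flow has period $2\pi i$ on the smooth fibers, and hence on all fibers. We get an action $\zeta\mapsto\rho_\zeta$ of $\bbC^*$ on the family which fixes all nodes and preserves all components. On $E_\tau$ the element $\ee(t)$ acts by $x\mapsto x+t$.

For each summand $L^l\otimes J_\varepsilon$ in \eqref{decomp}, those of $\clV$ included, choose a root of unity $\zeta$ with $\zeta^{-ld}=\varepsilon$. On smooth fibers $\rho_\zeta^*L^l\simeq L^l\otimes J_\varepsilon$, by the computation in Lemma \ref{normal}(2). On a singular fiber the quotient of these two bundles has degree $0$ on each component, and it has a nonzero section by semicontinuity, so it is trivial as well. By Grauert's theorem there are, locally on the base, isomorphisms
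$$\iota:\rho_\zeta^*L^l\longrightarrow L^l\otimes J_\varepsilon,$$
unique up to a unit on the base.

The bundle $J_\varepsilon^o$ is canonically trivial, so $\iota^{\otimes o}$ lifts $\rho_\zeta$ to $L^{lo}$. Let $o'$ be the order of $\zeta$. The $o'$-fold iterate of this lift is a unit on the base. Call $\iota$ {\em normalized} if this unit is $1$. The normalized isomorphisms form a $\mu_{oo'}$-torsor over the base. On a smooth fiber, give $L$ a metric of invariant curvature. Then $\iota$ multiplies norms by a constant, and the constant is $1$ if $\iota$ is normalized.

{\em Step 3: comparison.} Choosing a normalized $\iota$ for each summand in \eqref{decomp} defines finite \'etale covers of $\clT_b$ and of $\clT'_b$ of the same degree. The formula
$$u_i=\iota_i(\rho_{\zeta_i}^*u'_i)$$
is an isomorphism between these covers. Indeed all $\rho_\zeta$ fix the nodes, so $u$ vanishes at a node if and only if $u'$ does. The same formula, applied to the summands of $\clU$, identifies the two pull-backs of $\clE$. These identifications do not change the curve, and they preserve all $L^2$ norms. Hence $\eu(\clT_b)=\eu(\clT'_b)$.
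\end{pf}

Note that the identification in Step 3 does not respect the sections $\sigma$. Only the bundles and their metrics are being compared.

\section{Comparison formula}

\subsection{Comparison of Euler numbers}
\begin{thm}\label{euler}
Let $\beta\in\Lambda$ have degree $d>0$. Then
$$M_\beta(X)-M_\beta(Y)=\frac{m+1}{48}\big(w(\bar\beta)-\delta_{\bar\beta,0}\big)\frac{\kappa^d}{d}.$$
\end{thm}
\begin{pf}
If $\bar\beta\neq0$, the last term of \eqref{split} is absent. If $\bar\beta=0$, subtract from \eqref{split} the same equation for the trivial group; the last terms cancel by Proposition \ref{untwisted}. In both cases let $R\to\infty$ and apply Propositions \ref{thick} and \ref{twisted}.
\end{pf}

\subsection{Wall-crossing in integral classes}\label{wall}
Let $\alpha$, $\Gamma$ and $\clG$ be as in Section \ref{gerbes}. We evaluate the two sides of Theorem \ref{Zhou}.

\begin{lem}\label{left}
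$\deg[Q^{0+}_{1,0}(\clG,d)]^{vir}=r\sum M_\beta(X)$, where the sum is over the classes $\beta$ with $\deg\beta=d$ and $\alpha(\beta)=1$.
\end{lem}
\begin{pf}
Composing with $[V/\Gamma]\to[V/\hG]$ and passing to the relative coarse curve \cite[Section 9]{AV} defines a morphism $\clQ_d^\Gamma\to\clQ_d^\hG$, under which $\clE$ pulls back to $\clE$. By Lemma \ref{smooth} it is enough to find its degree over $\clQ^\circ_\beta$. The fiber over $(C,P,u)$ is the groupoid of lifts of $P$ to $\Gamma$. The obstruction to lifting is $\alpha(\beta)\in H^2(C,\mu_r)=\mu_r$. When it is trivial there are $r^2$ lifts, each with $r$ automorphisms, so the degree is $r$.
\end{pf}

\begin{lem}\label{right}
The $I$-function of $\clG$ is obtained from \eqref{Ifun} by placing the coefficient of $q^k$ in the component with index $\alpha(k\ell)^{-1}$.
\end{lem}
\begin{pf}
We recall the definition from \cite{CCK} and \cite[Section 1.10]{Zh}. One takes the locus of $\bbC^*$-fixed quasimaps from $\bbP^1$, twisted to some order $o$ at $\infty$, whose whole degree is concentrated in a base point at $0$. One forms the inverse Euler class of its virtual normal bundle, omitting the deformation of the marking $\infty$. This class is pushed forward by evaluation at $\infty$, followed by inversion of the band, and multiplied by $o$.

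For $Y$, the fixed locus in degree $k$ is $Y$, and the result is \eqref{Ifun}. Since $\bbP^1$ is simply connected, the fixed loci for $X$ and their normal bundles are the quotients by $G$ of those for $Y$. So $X$ has the same $I$-function.

A $\hG$-bundle of class $k\ell$ on $\bbP^1$ has a representable lift to $\Gamma$ on exactly one curve twisted only at $\infty$. The lift has monodromy $\alpha(k\ell)$ at $\infty$, is unique up to isomorphism, and has automorphism group $\mu_r$; this is the genus $0$ case of the count in \cite[Section 4]{AJT}. So the fixed locus for $\clG$ is a $\mu_r$-gerbe over $X$. Its virtual normal bundle is pulled back from $X$, because $[W/\Gamma]\to[W/\hG]$ is \'etale. The relevant component of the rigidified inertia stack is a $\mu_r/\mu_o$-gerbe over $X$, where $o$ is the order of $\alpha(k\ell)$. Thus the evaluation map has degree $1/o$, which cancels the factor $o$.
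\end{pf}

\begin{prop}\label{refined}
$\displaystyle\sum_{\deg\beta>0}M_\beta(X)q^\beta=F_X-\Delta_X$.
\end{prop}
\begin{pf}
Put $T=(1-I_0)\psi+I_1H$, a series in $q=q^\ell$. The dilaton and divisor equations, together with
$$\langle\psi\rangle^X_{1,1,0}=\frac{\chi(X)}{24},\qquad\langle H\rangle^X_{1,1,0}=-\frac1{24}\int_XH\,c_{m-1}(X),$$
give
\begin{equation}\label{dilaton}
\sum_{(k,\beta)\neq(0,0)}\frac{q^\beta}{k!}\langle T,\dots,T\rangle^X_{1,k,\beta}=F_X-\Delta_X .
\end{equation}
Apply Lemma \ref{right} and Theorem \ref{AJT} to the right side of Theorem \ref{Zhou}. A term in which the insertions carry $q^{d_1},\dots,q^{d_k}$ vanishes unless $\alpha(\beta+\sum d_i\ell)=1$, and in that case it is $r$ times the corresponding term of \eqref{dilaton}.

Fix $d>0$. For $\beta$ in the finite set $\Lambda_d$ of classes of degree $d$, let $f(\beta)$ be $M_\beta(X)$ minus the coefficient of $q^\beta$ in $F_X-\Delta_X$. By Lemma \ref{left}, Theorem \ref{Zhou} now says that
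$$\sum_{\beta\in\Lambda_d,\ \alpha(\beta)=1}f(\beta)=0$$
for every character $\alpha$ of $\Lambda$ of finite order. Replacing $\alpha$ by $\alpha\cdot\ee(x\deg)$ with $x\in\bbQ$, we see that $f$ sums to zero over every level set of $\alpha$ in $\Lambda_d$. Hence $\sum_\beta\alpha(\beta)f(\beta)=0$ for all such $\alpha$. The set $\Lambda_d$ injects into a finite quotient of $\Lambda$, and Fourier inversion on that quotient gives $f=0$.
\end{pf}

\section{Gromov-Witten theory of free quotients}
We can now compute the invariants of $X$ and compare them with the predictions.

\subsection{Genus one invariants}
\begin{thm}\label{main}
Let $Y$ be a smooth Calabi-Yau complete intersection of dimension $m\geq3$ in a projective space, let $G$ be a finite group acting freely on $Y$, and let $X=Y/G$. Then, with $Q^\beta=q^\beta\exp(\deg\beta\cdot I_1/I_0)$,
\begin{multline*}
\sum_{\substack{\beta\in H_2(X,\bbZ)\\ \deg\beta>0}}N_\beta(X)Q^\beta
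=F_Y-\Big(1-\frac1{|G|}\Big)\Delta_Y\\
+\frac{m+1}{48}\Big(\log(1-\kappa q)+\sum_{\deg\beta>0}w(\bar\beta)\frac{\kappa^{\deg\beta}}{\deg\beta}\,q^\beta\Big).
\end{multline*}
\end{thm}
\begin{pf}
Apply Proposition \ref{refined} to $X$ and to $Y$, subtract, and use Theorem \ref{euler} and $\Delta_Y=|G|\Delta_X$.
\end{pf}

The series $F_Y$ is known in closed form in all dimensions \cite{Zi}, \cite{Po}, so Theorem \ref{main} determines every $N_\beta(X)$. The classes with $\bar\beta\neq0$ occur only in the last sum, and for them the result does not depend on \cite{Zi} or \cite{Po}.

\subsection{Projective representations}
A class $\phi\in H^2(G,\bbC^*)$, or {\em discrete torsion} \cite{Va}, is the same as a character of $H_2(G,\bbZ)$. Let $\irr(\phi)$ be the number of irreducible representations of the group algebra of $G$ twisted by $\phi$. Let $F_X^\phi$ be the result of substituting $\phi(\bar\beta)q^{\deg\beta}$ for $q^\beta$ in $F_X$.

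By \eqref{Hopf}, $\phi_V(\bar\beta)=\ee(\deg\beta)$ is a well defined character of $H_2(G,\bbZ)$. Let $\nu$ be its order, and put $\xi=(\kappa q)^{1/\nu}$.

\begin{thm}\label{product}
For every $\phi\in H^2(G,\bbC^*)$,
$$F_X^\phi=F_Y-\Big(1-\frac1{|G|}\Big)\Delta_Y-\frac{m+1}{48}\sum_{j=0}^{\nu-1}\big(\irr(\phi\phi_V^j)-1\big)\log\big(1-\ee(-j/\nu)\xi\big).$$
\end{thm}
\begin{pf}
By Schur's theorem, $\irr(\phi)$ is the number of conjugacy classes of elements $a$ for which the character $b\mapsto\phi(a\wedge b)$ of the centralizer of $a$ is trivial. Summing first over $b$, we obtain
$$\sum_\gamma w(\gamma)\phi(\gamma)=\frac1{|G|}\sum_{ab=ba}\phi(a\wedge b)=\irr(\phi).$$
All degrees lie in $\frac1\nu\bbZ$, and the classes of degree $k/\nu$ correspond bijectively to the elements $\gamma$ with $\phi_V(\gamma)=\ee(k/\nu)$. Hence
$$\sum_{\deg\beta=k/\nu}w(\bar\beta)\phi(\bar\beta)=\frac1\nu\sum_{j=0}^{\nu-1}\ee(-jk/\nu)\irr(\phi\phi_V^j).$$
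So the last sum in Theorem \ref{main} becomes $-\sum_j\irr(\phi\phi_V^j)\log(1-\ee(-j/\nu)\xi)$. Finally, $1-\kappa q=\prod_j(1-\ee(-j/\nu)\xi)$.
\end{pf}

For threefolds, the theorem of Zinger and Popa is the formula
$$F_Y=\Delta_Y-2\log I_0-\frac12\log\Big(1+q\frac d{dq}\frac{I_1}{I_0}\Big)-\frac1{12}\log(1-\kappa q)$$
predicted in \cite{BCOV}. Inserting it in Theorem \ref{product} gives the following.

\begin{cor}\label{three}
If $m=3$, then
$$F^\phi_X=\Delta_X-2\log I_0-\frac12\log\Big(1+q\frac d{dq}\frac{I_1}{I_0}\Big)
-\sum_{j=0}^{\nu-1}\frac{\irr(\phi\phi_V^j)}{12}\log\big(1-\ee(-j/\nu)\xi\big).$$
\end{cor}

For $\phi=1$ the coefficient of $\log(1-\xi)$ is $-\frac1{12}$ times the number of irreducible representations of $G$, in agreement with the rule of Gopakumar and Vafa. For the $\bbZ/3$ quotient of an intersection of two cubics this is the value $-\frac3{12}$ which they quote from Klemm \cite[Section 3.1]{GV}.

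\begin{cor}\label{AMcor}
Let $G=(\bbZ/5)^2$ act on $\bbP^4$ by $z_j\mapsto\ee(j/5)z_j$ and $z_j\mapsto z_{j+1}$. Let $Y$ be a smooth invariant quintic on which the action is free, for instance the Fermat quintic. Then, with $\xi=5q^{1/5}$,
\begin{multline*}
F_X=\frac1{12}\frac{I_1}{I_0}-\frac73\log I_0-\frac12\log\Big(1+q\frac d{dq}\frac{I_1}{I_0}\Big)\\
-\frac{25}{12}\log(1-\xi)-\frac1{12}\log(1+\xi+\xi^2+\xi^3+\xi^4).
\end{multline*}
\end{cor}
\begin{pf}
The lifts of the two generators commute up to a primitive fifth root of unity, and $H_2(G,\bbZ)=\bbZ/5$. By Lemma \ref{class}, $\phi_V$ is injective. So $\nu=5$, and classes are determined by their degrees. We have $\irr(1)=25$ and $\irr(\phi_V^j)=1$ for $1\leq j\leq4$. Finally $\chi(X)=-8$ and $\int_XHc_2(X)=2$.
\end{pf}

This is the formula of \cite[Section 4]{AM}. Their parameter $\psi$ is $1/\xi$, their variable $q$ is $Q^{1/5}$ with $Q=Q^\ell$, and their function $F_1$ equals $2F_X-\frac16\log Q$ up to a constant. In particular
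$$F_X=10\,Q^{1/5}+25\,Q^{2/5}+\frac{250}3\,Q^{3/5}+\frac{625}2\,Q^{4/5}+\frac{10915}{12}\,Q+\cdots.$$
After subtracting the usual contributions of multiple covers and of the $115$ lines, one finds their numbers $10,10,70,280,888$.

We end with a case in which $H_2(X,\bbZ)$ has torsion.

\begin{example}
Let $G=(\bbZ/2)^3$ act diagonally on $\bbP^7$ through its eight characters, and let $Y$ be the intersection of four general diagonal quadrics. The fixed locus of each involution consists of two coordinate subspaces $\bbP^3$, which miss $Y$. Here $H_2(X,\bbZ)=\bbZ\oplus(\bbZ/2)^3$, and each nonzero $\gamma\in H_2(G,\bbZ)=\bigwedge^2G$ is represented by six pairs $(a,b)$. By Theorem \ref{main}, for each of these seven classes,
$$\sum_{d>0}N_{(d,\gamma)}(X)\,Q^d=-\frac1{16}\log(1-256q)=16\,Q+1024\,Q^2+\cdots.$$
\end{example}

\appendix
\section{Top Chern forms on orbifolds with boundary}\label{app}
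We record the standard facts of Chern-Weil theory used above. Let $Z$ be a compact oriented orbifold with boundary, of real dimension $2D$, and let $\clE$ be a complex vector bundle of rank $D$ on $Z$. For two connections $\nabla_0,\nabla_1$ on $\clE$, the transgression form $CS(\nabla_0,\nabla_1)$ of the segment joining them satisfies
$$c_D(\nabla_1)-c_D(\nabla_0)=d\,CS(\nabla_0,\nabla_1),$$
and it vanishes where the two connections agree. By Stokes' theorem, $\eu(Z)=\int_Zc_D(\nabla)$ therefore depends only on the restriction of $\nabla$ to a neighborhood of $\partial Z$. Under pull-back by a proper \'etale map of constant degree, representable or not, it is multiplied by that degree.

Now let $\sigma$ be a nowhere vanishing section of $\clE$, and let $h$ be any Hermitian metric. Split $\clE=\bbC\sigma\oplus\sigma^\perp$. Let $\nabla^\sigma$ be the direct sum of the connection on $\bbC\sigma$ for which $\sigma$ is parallel and the orthogonal projection of $\nabla$ to $\sigma^\perp$. It has a flat summand of rank one, so $c_D(\nabla^\sigma)=0$. With $\eta(h,\nabla,\sigma)=CS(\nabla^\sigma,\nabla)$ we obtain
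\begin{equation}\label{transgression}
\eu(Z)=\int_{\partial Z}\eta(h,\nabla,\sigma).
\end{equation}
The form $\eta$ has degree $2D-1$. It is given locally by a universal expression in $h$, $\nabla$, $\sigma$, $h(\sigma,\sigma)^{-1}$ and their derivatives. Hence it commutes with pull-back, in particular with restriction to $\partial Z$, and it is continuous under $C^\infty$ convergence of the data, provided the limiting section has no zeros.

\end{document}
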